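\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem{question}[defi]{Question}
\theoremstyle{plain}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\Nc}{\mathscr{N}^c}
\newcommand{\M}{\mathscr{M}}
\newcommand{\Hh}{\mathscr{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\om}{\tilde{\omega}}
\newcommand{\red}{/\!\!/}
\newcommand{\zh}{\zz[\tfrac12]}
\DeclareMathOperator{\Hom}{Hom}

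\title{Symplectic instanton homology: surgery away from the prime two,
and comparison with framed instanton homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the symplectic instanton homology $HSI(Y,c)$ of
Manolescu--Woodward and Cazassus agrees, with coefficients in $\zz/2$, with
framed instanton homology. After inverting $2$, it is free of rank
$|H_1(Y;\zz)|$ for every rational homology sphere, and it vanishes for every
admissible class $c$. This proves the version of the Atiyah--Floer conjecture
stated by Manolescu and Woodward, and shows that $HSI$ differs from Heegaard
Floer homology over every field.
\end{abstract}

\section{Introduction}

\subsection{Brief history}

The Atiyah--Floer conjecture predicts that the instanton homology of a
3-manifold can be recovered from the two Lagrangians which a Heegaard splitting
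defines in the moduli space of flat connections on the surface. This space is
singular. We compare two ways of avoiding its singularities. Throughout, $Y$ is
a closed connected oriented 3-manifold and $c\in H_1(Y;\zz/2)$.

\paragraph{Framed instanton homology}
Kronheimer and Mrowka \cite{KM} remove the reducible connections by a connected
sum with a 3-torus carrying a non-trivial bundle. This gives a relatively
$\zz/4$-graded group $I^\#(Y,c)$, see also \cite{Sc}. Wehrheim and Woodward
defined a symplectic counterpart in the moduli space of odd degree bundles, and
Daemi, Fukaya and Lipyanskiy \cite{DFL} proved that the two are isomorphic.

\paragraph{Symplectic instanton homology}
Manolescu and Woodward \cite{MW} work instead in the extended moduli space, and
obtain a relatively $\zz/8$-graded group $HSI(Y)$. They conjecture
\cite[Conjecture 1.2]{MW} that for an integral homology sphere,
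$HSI(Y)\otimes\qq$ is isomorphic, as a relatively graded vector space, to
Donaldson's group $\widetilde{HF}(Y)$ \cite[\S7.3.3]{D}. They also suggest an
isomorphism with the Heegaard Floer group $\widehat{HF}(Y)$, see
\cite[\S1.3]{C}.

Cazassus \cite{C} introduced the twisted groups $HSI(Y,c)$ and proved a
K\"unneth formula and a surgery exact sequence. Let $Y_\alpha,Y_\beta,Y_\gamma$
be the Dehn fillings of a manifold with torus boundary along curves with
$\alpha\cdot\beta=\beta\cdot\gamma=\gamma\cdot\alpha=-1$. If
$c_\alpha,c_\beta,c_\gamma$ come from a common class in that manifold and
$k_\alpha$ is the core of the first filling, the sequence is
\begin{equation}\label{triangle}
\cdots\to HSI(Y_\alpha,c_\alpha+k_\alpha)\to HSI(Y_\beta,c_\beta)\to
HSI(Y_\gamma,c_\gamma)\to\cdots .
\end{equation}
He deduced that $HSI$ is free of rank $|H_1(Y;\zz)|$ for certain plumbed
manifolds, certain large surgeries, and double covers of quasi-alternating
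links. Naturality is established in \cite{C2}, and Horton \cite{H} developed a
parallel theory using traceless representations.

\subsection{Results}

In general \eqref{triangle} only gives inequalities between its terms. We
address two problems:
\begin{itemize}
\item[(A)] compute these terms for arbitrary rational homology spheres;
\item[(B)] relate $HSI$ to gauge theory.
\end{itemize}

\paragraph{Statement of the main results}
Call $c$ \emph{admissible} if it has odd intersection number with some class in
$H_2(Y;\zz)$. Our answer to (A) is the following.

\begin{theo}[Surgery away from two]\label{thA}\leavevmode
\begin{enumerate}
\item[(i)] If $c$ is admissible, $HSI(Y,c)$ is a finite $2$-group.
\item[(ii)] If $b_1(Y)=0$, then for every $c$ the group $HSI(Y,c)$ is the direct
sum of $\zz^{|H_1(Y;\zz)|}$ and a finite $2$-group.
\item[(iii)] For every $(Y,c)$, every null-homologous knot $K\subset Y$ and every
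$n\in\zz$,
\[HSI(Y_{1/n}(K),c)\otimes\zh\simeq HSI(Y,c)\otimes\zh .\]
\end{enumerate}
\end{theo}

The prime $2$ is governed by (B). The group $HSI(Y,c)$ is the homology of a
complex $(CF(L_0,L_1),\partial_0)$, where $\partial_0$ counts strips which avoid
a hypersurface $R$. As in \cite[\S7.2]{C}, let $\partial_k$ count the strips
whose intersection number with $R$ is $k$.

\begin{theo}[Comparison]\label{thB}
For every $(Y,c)$ and suitable almost complex structures, only finitely many
$\partial_k$ are non-zero, and there is an isomorphism of relatively
$\zz/4$-graded abelian groups
\[I^\#(Y,c)\simeq H_*\Big(CF(L_0,L_1),\ \sum_{k\geq0}2^k\partial_k\Big).\]
In particular $HSI(Y,c;\zz/2)\simeq I^\#(Y,c;\zz/2)$.
\end{theo}

\paragraph{Applications}

\begin{cor}\label{corMW}
Conjecture 1.2 of \cite{MW} is true. On the other hand, there is no field of
coefficients over which $HSI$ and $\widehat{HF}$ agree for all integral homology
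spheres.
\end{cor}

Li and Ye \cite{LY} and Ghosh and Miller Eismeier \cite{GM} attach to a knot
$K\subset S^3$ two integers $r(K),m(K)$ such that
$\dim I^\#(S^3_{p/q}(K),c;\zz/2)=q\,r(K)+|p-q\,m(K)|$ for all $c$ and all reduced
fractions $p/q\neq m(K)$ with $q>0$. For knots in $S^3$, the sequence
\eqref{triangle} can thus be replaced by a formula.

\begin{cor}\label{corsurg}
If $p/q\notin\{0,m(K)\}$, then $HSI(S^3_{p/q}(K),c)$ is the direct sum of
$\zz^{|p|}$ and exactly $\frac12\big(q\,r(K)+|p-q\,m(K)|-|p|\big)$ non-trivial
cyclic $2$-groups.
\end{cor}

\paragraph{Idea of the proofs}
We show that the compactified extended moduli space in genus $g$ and the odd
moduli space in genus $g+1$ are the resolution and a smoothing of one space with
a family of $A_1$ singularities. A strip crossing the singular locus $k$ times
deforms to $2^k$ strips in the smoothing. This is the mechanism of the formula of
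Abramovich--Bertram and Vakil for curves in surfaces \cite{AB,V}, whose
symplectic version is in \cite{BP}. Our local model is suggested by the
description of the odd moduli space in genus two by a pencil of quadrics, used
in Floer theory by Smith \cite{Sm}. Theorem \ref{thB} has a gauge-theoretic
parallel, announced by Daemi, Miller Eismeier and Scaduto (see
\cite[\S2.3]{GM}), which expresses $I^\#$ by deforming the differential of their
group $\widetilde I$. We do not use it.

For the 3-torus, an area estimate leaves only $\partial_0$ and $\partial_1$, and
Scaduto's computation of $I^\#$ forces $\partial_0$ to be acyclic over $\zh$.
Theorem \ref{thA} follows from this single example by surgery arguments. These
are close to the ones Fr{\o}yshov \cite[\S6]{F} uses to prove that $u^2-64$ is
nilpotent. What remains open is described in Section \ref{persp}.

\section{Review of symplectic instanton homology}

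\subsection{The extended moduli space}

We refer to \cite{MW} for the following facts. Let $G=SO(3)$, let $T\subset G$ be
the standard maximal torus, and normalize the invariant norm of
$\g=\mathfrak{su}(2)$ by $|\mathrm{diag}(i,-i)|=1$. Let
$Y=H_0\cup_\Sigma H_1$ be a splitting of genus $g\geq1$. Put
\[\Hh=SU(2)^{2g},\qquad \Phi=\prod_i[A_i,B_i]\colon\Hh\to SU(2),\qquad
P=\Phi^{-1}(-1).\]
The submanifold $P$ is connected of codimension three, and $G$ acts freely on
it. On the simply connected manifold $\N=\Hh\setminus P$ write
\[\Phi=\exp(2\pi\theta),\qquad t=|\theta|<\tfrac12,\qquad \tau=\tfrac12-t .\]
The form $\om=-\frac1{4\pi^2}\int\mathrm{tr}(a\wedge b)$ is symplectic on $\N$,
with integral periods, and $\theta$ is the moment map. On $\{t>0\}$ the function
$t$ generates a free circle action of period one. Cutting at $t=\frac12$ gives a
closed manifold
\[\Nc=\N\cup R,\qquad R=P/T\times S^2,\]
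where the last coordinate is $\theta/|\theta|$. The form $\om$ extends to $\Nc$,
and $c_1=4[\om]$. Its kernel $\K$ consists of the vectors tangent to the fibres
of $R\to P/G\times S^2$. We orient these spheres so that their intersection
number with $R$ is $-2$. There is also a symplectic form $\omega$ on $\Nc$,
positive on $\K$, equal to $\om$ near $\{t=0\}$ and cohomologous to it on $\N$.

The group $H^1(\Sigma;\zz/2)$ acts on $\Nc$ by changing the signs of the
holonomies. Represent $c$ by a curve in $\Sigma$, with dual class $\eta$. The
Lagrangians which compute $HSI(Y,c)$ are \cite[\S4.1]{C}
\[L_0=\Hom(\pi_1H_0,SU(2)),\qquad L_1=\eta\cdot\Hom(\pi_1H_1,SU(2)).\]
They are copies of $SU(2)^g$ contained in $\{t=0\}$, and their unique spin
structures orient all spaces of strips. We make them transverse by a small
Hamiltonian perturbation supported near $\{t=0\}$. We write $I(u)$ for the index
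of a strip and $A(u)$ for its $\om$-area.

\begin{lemma}\label{index}
For a strip $u$ in $\Nc$ from $x$ to $y$, not necessarily holomorphic, the
quantities $I(u)-8A(u)\in\rr$ and $A(u)-\frac12\,u\cdot R\in\rr/\zz$ depend only
on $x$ and $y$.
\end{lemma}

\begin{proof}
Two such strips differ by a spherical class, so the first claim is monotonicity.
A class with zero intersection with $R$ comes from $H_2(\N)$ and has integral
area. It remains to find a class of area $\pm\frac12$ meeting $R$ once. In
quaternionic notation, take the arc $A_1=e^{i\pi t}$, $B_1=j$,
$0\le t\le\frac12$, with the other holonomies trivial. Along it
$\Phi=e^{2\pi it}$. Its $T$-orbit is a disc of area $\pm\frac12$ meeting $R$
once, which we close up in the Lagrangian $\{A_1=\dots=A_g=1\}$.
\end{proof}

Thus $\partial_k$ has degree $4k-1$ for the $\zz/8$-grading.

\subsection{Almost complex structures}

We need more freedom in the reference almost complex structure than is stated in
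\cite{MW}.

\begin{defi}
An almost complex structure $J$ on $\Nc$ is \emph{adapted} if it preserves $TR$
and $\K$, induces the chosen orientation of $\K$, and satisfies $\om(v,Jv)>0$ for
all non-zero $v\notin\K$.
\end{defi}

The reference structure $\tilde J$ of \cite{MW} is $\om$-compatible on $\N$. By
continuity and \cite[Assumption 2.5]{MW}, it is adapted.

\begin{lemma}\label{adapted}
Let $J,J'$ be adapted, with $J'$ compatible with $\om$ on $\N$, and put
$W=(J+J')^{-1}(J-J')$. For any smooth function $\chi$ with values in $[0,1]$, the
structure $J'(1+\chi W)(1-\chi W)^{-1}$ is adapted. Moreover, $HSI$ can be
computed with any adapted reference structure.
\end{lemma}

\begin{proof}
On $\N$ the first claim is the usual convexity of tame structures in the Cayley
chart. Along $R$ the same convexity applies on $\K$ and on $T\Nc/\K$. Hence the
inverses exist there too, and $W$ preserves $\K$ and $TR$.

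In particular any adapted $J$ is joined to $\tilde J$ by a path $J_r$ of adapted
structures. By compactness of the unit sphere bundle, $\om+\epsilon\omega$ tames
all the $J_r$ for small $\epsilon>0$, and on $\N$ this form is cohomologous to a
multiple of $\om$. A $J_r$-holomorphic sphere has non-negative Chern number. If
that number is zero, the sphere is tangent to $\K$, and so covers a fibre. These
are the properties used in \cite[Proposition 2.10]{MW} to bound the energy and to
exclude bubbling, so the continuation argument given there applies to $J_r$.
\end{proof}

\section{The odd moduli space as a smoothing}

The aim of this section is Proposition \ref{model}, which relates $\Nc$ to the
odd moduli space in genus $g+1$.

\subsection{Gluing a torus}

Let $Q=SU(2)^2$, let $\Psi\colon Q\to SU(2)$ be the commutator, and set
\[\M=\{(\rho,q)\in\Hh\times Q\mid\Phi(\rho)\Psi(q)=-1\}/G,\qquad
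L_i^\#=(L_i\times\Psi^{-1}(-1))/G,\]
with $L_i$ unperturbed. The symplectic manifold $\M$ is closed and simply
connected, with $c_1$ equal to four times the symplectic class,
$\pi_2(\M)=\zz$, and minimal Chern number $2$. The $L_i^\#$ are the embedded
Lagrangians of the splitting of $Y\#T^3$ into the pieces
$H_i\natural(T^2\times[0,1])$. The following is therefore a special case of
\cite[Theorems 1 and 2]{DFL}.

\begin{theo}[Daemi--Fukaya--Lipyanskiy]\label{dfl}
For a certain system of coherent orientations,
$HF(L_0^\#,L_1^\#)\simeq I^\#(Y,c)$ as relatively $\zz/4$-graded abelian groups.
\end{theo}

Both $\Hh$ and $Q$ are quasi-Hamiltonian spaces \cite{AMM}. For such a space
$(Z,\Phi)$, the open sets $Z^\pm=\{\Phi\neq\mp1\}$ are Hamiltonian $G$-manifolds,
with moment maps defined by $\Phi=\pm\exp(2\pi\theta^\pm)$ and
$|\theta^\pm|<\frac12$. On the cross-section, that is the preimage of the open
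alcove, the two symplectic forms agree and the moment maps differ by a constant.
So on $Z^+\cap Z^-$ the two structures have the same equivariant
symplectomorphisms and the same invariant Hamiltonian flows. We have $\N=\Hh^+$,
and $\M$ is a union of two symplectic open sets:
\begin{equation}\label{cover}
\M=(\Hh^+\times Q^-)\red G\ \cup\ (\Hh^-\times Q^+)\red G .
\end{equation}
The function $\tau$ extends continuously to $\Hh$, hence to $\M$. On the second
open set it is the norm of the moment map of $Q^+$.

\subsection{The punctured torus}

\begin{lemma}\label{Qminus}
As a Hamiltonian $G$-manifold, $Q^-$ is isomorphic to the open disc bundle
$D^*G\subset T^*G$ of radius $\frac12$.
\end{lemma}

\begin{proof}
The action on $Q^-$ is free, so $\theta^-$ is a proper submersion onto the open
ball $B$ of radius $\frac12$. Its zero level is a single orbit. Radial transport
by an invariant connection identifies $Q^-$ equivariantly with $G\times B=D^*G$,
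respecting the moment maps. The difference of the two symplectic forms is then
basic, and equals $d\beta$ for a form $\beta$ pulled back from the quotient,
which is a ball.

At a non-zero level, the two reduced forms are area forms of the same total area
on $G/T$. Hence every convex combination of the two symplectic forms has
non-degenerate reductions, and is itself non-degenerate because the action is
free. The Moser vector field of $\beta$ is invariant and tangent to the compact
levels of $\theta^-$. Its flow gives the isomorphism.
\end{proof}

Let $V$ be the total space of $\mathcal O(2)\otimes\mathfrak{sl}_2(\cc)$ over
$\pp^1$, with points $(w,v)$. The group $PGL_2(\cc)\supset G$ acts on $v$ by
conjugation. Give $\pp^1$ the round form of area $1$, and give $V$ the minimal
coupling form defined by the invariant connection of $\mathcal O(2)$. Near the
zero section this form is K\"ahler. The moment map $\mu$ of $G$ is proportional
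to $[v,v^*]$, so that $|v|^4$ is a positive linear combination of $|\det v|^2$
and $|\mu|^2$. Fix a section $f$ of $\mathcal O(4)$ with simple zeros, and put
\[Q_s=\{(w,v)\in V\mid -\det v=s\,f(w)\},\qquad 0\le s\le s_0 .\]
For $s>0$ this is smooth, while $Q_0$ is a bundle of nilpotent cones. Its
resolution is $\widetilde Q_0=\{(w,v,\ell)\mid\ell\in\pp^1,\ v|_\ell=0\}$. If $s_0$
and $\tau_0$ are small, all the sets $Q_s\cap\{|\mu|\le\tau_0\}$ are compact and
lie near the zero section.

\begin{lemma}\label{Qplus}
For small $\tau_0$, the Hamiltonian $G$-manifolds
$Q^+\cap\{|\theta^+|<\tau_0\}$ and $Q_{s_0}\cap\{|\mu|<\tau_0\}$ are isomorphic.
\end{lemma}

\begin{proof}
In both spaces the fixed set of $T$ is a symplectic torus $E$ of area $2$. In
$Q^+$ it consists of the pairs of diagonal matrices. In $Q_{s_0}$ it is the double
cover $\{\lambda^2=s_0f(w)\}$ of $\pp^1$. The Weyl involution of $E$ has four fixed
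points, which are the fixed points of $G$. The zero level of the moment map is
$G\cdot E$. Away from the four points it is the coisotropic submanifold
$(S^2\times E^\circ)/\pm$, where $E^\circ$ is the punctured torus, with the
two-form pulled back from $E^\circ$.

At each fixed point of $G$ the tangent representation is $\g\otimes\cc$. The
equivariant Darboux theorem gives isomorphisms between the two spaces near the
four points. These induce area-preserving germs between the spheres $E/\pm$.
Since the total areas agree, the germs extend, by Moser's argument, to an
area-preserving diffeomorphism of the punctured spheres. Lift it to the tori.
Near each puncture the lift agrees with the Darboux isomorphism up to the Weyl
involution, and we remove this discrepancy by composing the Darboux chart with
$-1$.

We now have an equivariant isomorphism of the smooth parts of the zero levels
which matches the four local isomorphisms. The relative equivariant coisotropic
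neighbourhood theorem extends all of them to a neighbourhood of the zero level.
The lemma follows because the moment maps are proper.
\end{proof}

\subsection{The model near the hypersurface}\label{secmodel}

Choose a connection on $P\to P/G$ and a compatible almost complex structure on
$P/G$. They give the bundle $\V=P\times_GV$ an almost complex structure $J_\V$,
and a minimal coupling form which tames $J_\V$ near $\{v=0\}$. Put $\tau=|\mu|$
on $\V$, and
\[X_s=(P\times_GQ_s)\cap\{\tau<\tau_0\},\qquad
\widetilde X_0=(P\times_G\widetilde Q_0)\cap\{\tau<\tau_0\}.\]
The $X_s$ are $J_\V$-complex. We also write $J_\V$ for the analogous structure
on $\widetilde X_0$.

\begin{prop}\label{model}
For small $\tau_0$ there are
\begin{enumerate}
\item[(i)] a symplectomorphism of $\N$ onto $\{\tau>0\}\subset\M$, which takes
$L_i$ to $L_i^\#$ and commutes with the action of $H^1(\Sigma;\zz/2)$;
\item[(ii)] symplectomorphisms $\iota_s\colon\M\cap\{\tau<\tau_0\}\to X_s$ for
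$0<s\le s_0$, preserving $\tau$.
\end{enumerate}
On $\{0<\tau<\tau_0\}$ the family $\iota_s$ extends smoothly to $s=0$. Under (i),
$\iota_0$ extends to a diffeomorphism $\Nc\cap\{\tau<\tau_0\}\to\widetilde X_0$,
which identifies $R=P/T\times S^2$ factor by factor with the exceptional divisor
$(P\times_G\pp^1)\times\pp^1$.
\end{prop}

\begin{proof}
Near its zero level, $\Hh^-$ is isomorphic to a neighbourhood of $P$ in
$P\times\g^*$ with the minimal coupling form. Therefore
$(\Hh^-\times Z)\red G=P\times_GZ$ for any Hamiltonian $G$-manifold $Z$ with small
moment image. With \eqref{cover} and Lemma \ref{Qplus}, this gives
$\iota_{s_0}$. Symplectic parallel transport in the family $Q_s$ is equivariant
and preserves $\mu$. It is thus defined from $s_0$ to any $s>0$, and, where
$\mu\neq0$, smoothly up to $s=0$. This gives the $\iota_s$. Since
$(\N\times D^*G)\red G=\N$, any isomorphism $Q^-\simeq D^*G$ gives (i). It remains
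to choose this isomorphism well.

The cross-section of $D^*G$ in the shell $|\theta^-|=\frac12-\tau$,
$0<\tau<\tau_0$, and the cross-section of $Q_0$ in the shell $|\mu|=\tau$ are
both $SO(3)\times(0,\tau_0)$ with the form $d((\tau-\frac12)\alpha)$. Here
$\alpha$ is the invariant connection form of the circle bundle $SO(3)\to S^2$.
This gives a standard identification of the two shells. Lemma \ref{Qminus},
Lemma \ref{Qplus} and parallel transport give a second one. They differ by an
equivariant symplectomorphism $\phi$ of the shell.

We claim that $\phi$ is the time-one map of an invariant time-dependent
Hamiltonian. It induces a family of symplectomorphisms $\phi_\tau$ of the reduced
spaces $S^2$. As $\mathrm{Symp}(S^2)$ is connected and $\tau$ ranges over an
interval, the $\phi_\tau$ are generated by Hamiltonians depending smoothly on
$\tau$. Pull these back to the shell and compose $\phi$ with the inverse of their
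flow. On the cross-section the result is a rotation of the circle fibres by an
angle $a\colon S^2\times(0,\tau_0)\to\rr$. Being symplectic, it satisfies
$d\tau\wedge da=0$, and so is generated by a function of $\tau$. This proves the
claim. Cutting off the Hamiltonian by a function of $\tau$, we can modify the
isomorphism of Lemma \ref{Qminus} so that $\phi$ is the identity for small
$\tau$. Decrease $\tau_0$ accordingly.

Now $\iota_0$ is induced by the standard identification. It presents
$X_0\cap\{\tau>0\}$ as
\[\{(\rho,n,\tau)\in\Hh^-\times S^2\times(0,\tau_0)\mid\theta^-(\rho)=-\tau n\}.\]
Allowing $\tau=0$ gives the manifold with boundary whose symplectic cut is
$\Nc$. On the other side, $\tau$ is a multiple of $|v|^2$ on $Q_0$ and generates
the rotation of $v$, so the same cut is $\widetilde X_0$.
\end{proof}

Near $R$ the form $\om$ is thus pulled back by the pseudo-holomorphic map
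$\widetilde X_0\to\V$, whose differential has kernel $\K$. Hence $J_\V$ is adapted
near $R$.

\section{Comparison of the differentials}\label{seccomp}

In this section we prove Theorem \ref{thB}. Let $J$ be an adapted structure on
$\Nc$ which equals $J_\V$ on $\{\tau\le2\tau_1\}$ for some small $\tau_1>0$. Near
$L_0\cup L_1$, take it compatible, time-dependent and generic. Then all
$J$-holomorphic strips are regular, and those of index one are transverse to $R$
\cite[Lemma 2.3, Corollary 2.4]{MW}. By transversality of evaluation maps, those
of index one also avoid $R\cap\{f(w)=0\}$, which has codimension four. We define
the $\partial_k$ with this $J$. By Lemma \ref{adapted}, $\partial_0$ computes
$HSI(Y,c)$.

For small $s>0$ define a tame structure $J_s$ on $\M$. It equals $\iota_s^*J_\V$ on
$\{\tau\le\tau_1\}$ and $J$ on $\{\tau\ge2\tau_1\}$, and is interpolated in between
so that on $\N$ it depends smoothly on $s\geq0$, with $J_0=J$. By a $J_s$-strip we
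mean a holomorphic strip in $\M$ if $s>0$, and in $\Nc$ if $s=0$. All these strips
are compared in two fixed charts: $\{\tau>\tau_1/2\}\subset\N$ and
$\{\tau<\tau_1\}\subset\V$.

\subsection{Compactness}

\begin{lemma}\label{compact}
Let $s_n\geq0$ tend to $0$, and let $u_n$ be non-constant $J_{s_n}$-strips from
$x$ to $y$, of index at most one. Up to translations, a subsequence consists of
strips of index one and converges smoothly in the two charts, without breaking,
to the image of a $J$-strip of index one in $\Nc$.
\end{lemma}

\begin{proof}
The points $x,y$ are joined by a continuous strip in $\N$, so the constant
$I-8A$ is the same in $\M$ and in $\Nc$. The areas are therefore bounded, and we
may assume them equal. Also $x\neq y$, since otherwise the index would be a
positive multiple of $4$.

In the first chart the structures converge smoothly. In the second, all the
$u_n$ are holomorphic for the one structure $J_\V$, and stay in a compact set. So
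the estimates behind Gromov--Floer compactness, which are local in the target,
hold uniformly in $n$. Away from finitely many bubbling points, a subsequence
converges to a broken strip from $x$ to $y$ in $\N\cup X_0$. Its area is at most
$A(u_n)$, with strict inequality if there is a bubbling point.

Over a disc mapped to $\V$, the connection defines a holomorphic structure on the
pull-back of $P\times_GPGL_2(\cc)$. In a holomorphic trivialization, the component
$(w,v)$ of a $J_\V$-holomorphic map is holomorphic. No component of the limit lies
in $\{v=0\}$, because of the boundary conditions. Hence $v$ has isolated zeros,
and the line $\ker v$ extends holomorphically across them. Each component thus
lifts to a $J$-strip in $\Nc$ of the same area.

By Lemma \ref{index}, the lifts have total index at most $I(u_n)\le1$, with strict
inequality if area is lost. By regularity each non-constant lift has index at
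least one. So there is exactly one, its index is one, and there is no bubbling.
\end{proof}

\subsection{Deformation of a strip}

\begin{prop}\label{count}
There are finitely many $J$-strips of index one up to translation. For small
$s>0$, every non-constant $J_s$-strip of index at most one is regular of index
one. With the spin orientations, their count is $\sum_k2^k\partial_k$.
\end{prop}

\begin{proof}
Let $u$ be a $J$-strip of index one, meeting $R$ at $z_1,\dots,z_k$. Take small
discs $\Delta_j$ around these points. Near $w(u(z_j))$ choose a holomorphic square
root $\varphi_j$ of $f$, and consider the simultaneous resolution
\[\widetilde Q_\sigma=\{(w,v,\ell)\mid v\text{ acts on }\ell\text{ by }
\sigma\varphi_j(w)\},\qquad\sigma\in\rr .\]
This is a smooth family of complex $PGL_2(\cc)$-manifolds. For $\sigma\neq0$,
forgetting $\ell$ identifies $\widetilde Q_\sigma$ with an open set of
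$Q_{\sigma^2}$.

\emph{Existence.} Fix $e\in\{\pm1\}^k$. For $\sigma\ge0$, consider holomorphic strips
whose target is $P\times_G\widetilde Q_{e_j\sigma}$ over $\Delta_j$, and is
$(\N,J_{\sigma^2})$ outside smaller discs. The targets are glued over the annuli by
$\iota_{\sigma^2}$. Near the graph of $u$ this is a Cauchy--Riemann equation which
depends smoothly on $\sigma\geq0$, and $u$ is a regular solution for $\sigma=0$. Fix
the translation parameter by a local slice. By the implicit function theorem
there is a unique solution $u_{\sigma,e}$ near $u$ for small $\sigma$, and it is
regular. For $\sigma>0$ it is a $J_{\sigma^2}$-strip in $\M$. The linearized operators
form a continuous family of surjective Cauchy--Riemann operators with spin
boundary conditions, so $u_{\sigma,e}$ has the same index and the same sign as $u$.

\emph{Uniqueness.} Suppose that $u_n$ converges to $u$ as in Lemma \ref{compact},
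and put $\sigma_n=\sqrt{s_n}$. Over $\Delta_j$ choose holomorphic trivializations, as
in that proof, which converge with $n$. Write
\[v_n=\begin{pmatrix}a_n&b_n\\ d_n&-a_n\end{pmatrix}\longrightarrow
v=\begin{pmatrix}a&b\\ d&-a\end{pmatrix}.\]
Transversality to $R$ means that $v$ has a simple zero at $z_j$. Its derivative
there is nilpotent, so after conjugation $b'(z_j)\neq0$ and $a'(z_j)=d'(z_j)=0$.
For $\Delta_j$ small and $n$ large, $b_n$ then has a single simple zero
$\zeta_n\in\Delta_j$. Since $a_n^2+b_nd_n=\sigma_n^2\varphi_j(w_n)^2$, there is a sign
$e_j$ with
\[a_n(\zeta_n)=e_j\sigma_n\varphi_j(w_n(\zeta_n)).\]
The eigenline of $v_n$ for an eigenvalue $\lambda$ has slope $(\lambda-a_n)/b_n$. For
$\lambda=e_j\sigma_n\varphi_j(w_n)$ this function is holomorphic on $\Delta_j$. It
converges on $\partial\Delta_j$, hence on $\Delta_j$, to $-a/b$, which is the slope of
$\ker v$. So the corresponding lifts of $u_n$ converge to $u$, and $u_n$ is a
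translate of $u_{\sigma_n,e}$ for large $n$.

If $\sigma_n>0$, the slope for the opposite eigenvalue has a pole at $\zeta_n$, and
the corresponding lift is not $C^0$-close to $u$. Thus $u_n$ determines $e$, and
the $2^k$ strips $u_{\sigma,e}$ are distinct for small $\sigma>0$.

Lemma \ref{compact} and the uniqueness step with $s_n=0$ give the finiteness
statement. With $s_n>0$ they show that the $u_{\sigma,e}$ are the only non-constant
strips of index at most one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
A small generic perturbation of $J_s$ does not change the count in Proposition
\ref{count}. So $\sum2^k\partial_k$ is a Floer differential for $(L_0^\#,L_1^\#)$
with the spin orientations.

Two systems of coherent orientations differ by signs of generators and by a
character of the fundamental group of the path space, which is $\pi_2(\M)=\zz$.
The generator of that group has index $4$, so by Lemma \ref{index} the
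non-trivial character replaces $\partial_k$ by $(-1)^k\partial_k$. This does not
affect the homology. Indeed, conjugating by the map which is $1$ in degrees
$0,\dots,3$ and $-1$ in degrees $4,\dots,7$ turns one differential into the other,
up to a sign depending only on the degree modulo $4$. We conclude by Theorem
\ref{dfl}, and by universal coefficients for $\zz/2$.
\end{proof}

\section{The three-torus}

From now on we write $HSI'=HSI\otimes\zh$. The aim of this section is to show that
$HSI'(T^3,c)=0$ for $c\neq0$.

\subsection{An involution}

Suppose that $c$ is admissible, and choose $\xi\in H^1(Y;\zz)$ with $\xi(c)$ odd. Its
restriction to $\Sigma$ defines an involution $\varepsilon$ of $\Nc$ and of $\M$. This
involution preserves $L_0$ and $L_1$ and is free on $\N$. We may therefore choose
the Hamiltonian perturbation to be $\varepsilon$-invariant.

\begin{lemma}\label{invol}
A strip $u$ from $x$ to $\varepsilon x$, in $\Nc$ or in $\M$, satisfies
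$I(u)=8A(u)$. If it lies in $\N$, then $A(u)\equiv\frac12$ modulo $1$. In
particular $HSI_d(Y,c)\simeq HSI_{d+4}(Y,c)$ for all $d$.
\end{lemma}

\begin{proof}
The concatenation of $u$ and $\varepsilon u$ goes from $x$ to $x$, and has twice the
index and twice the area of $u$. This gives the first claim.

For a path $\gamma$ from $L_0$ to $L_1$ in $\N$, consider the area modulo $1$ of a
homotopy from $\gamma$ to $\varepsilon\gamma$. It depends neither on the homotopy,
nor on $\gamma$, nor on the invariant perturbation. Lift $\eta$ to
$\tilde\eta\in H^1(\Sigma;\zz)$. The abelian representations
$\exp(i\pi(a\xi+b\tilde\eta))$, for $(a,b)\in[0,1]^2$, form such a homotopy. Its area
is $\pm\frac12(\xi\cup\tilde\eta)[\Sigma]$, which is $\frac12$ modulo $1$ since
$\xi(c)$ is odd. So $\varepsilon$ has degree $4$, and by Lemma \ref{adapted} it
induces an automorphism of $HSI(Y,c)$.
\end{proof}

\subsection{An area estimate}

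\begin{prop}\label{area}
The data of Section \ref{secmodel} and the structure $J$ of Section
\ref{seccomp} can be chosen so that every $J$-strip satisfies
$u\cdot R\le3A(u)$.
\end{prop}

\begin{proof}
Give $\Sigma$ a complex structure and let $p$ be the puncture. By the
Narasimhan--Seshadri theorem, $P/G$ is the K\"ahler moduli space of stable rank two
bundles with determinant $\mathcal O(-p)$, and $P/T$ is the holomorphic
$\pp^1$-bundle of lines in their fibres at $p$. In Section \ref{secmodel} we use
this complex structure and the Chern connection on $P$. Let $J_R$ be the resulting
complex structure on $R=P/T\times S^2$.

A point of $\Hh^-$ defines a flat bundle on $\Sigma\setminus p$. Its canonical
extension across $p$ has a residue with eigenvalues $\frac12\pm\tau\in(0,1)$, and
depends smoothly on the point. For these weights, parabolic stability is the same
as stability of the underlying bundle. Recording the extension, the line of weight
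$\frac12+\tau$ (an eigenline of $\theta$), and $\theta/|\theta|$, we obtain a smooth
circle-invariant retraction
\[\pi\colon\Nc\cap\{t>0\}\to R .\]
By the Mehta--Seshadri theorem \cite{MS}, $\pi$ identifies the reduced space of the
circle action at each level $t\in(0,\frac12)$ with $R$. The reduced form $\omega_t$ is
the sum of the symplectic form of the parabolic moduli space and a round form on
$S^2$, so it is K\"ahler for $J_R$ \cite{BG}.

Identify all the levels with one circle bundle over $R$. Then
$\om=\pi^*\omega_t+dt\wedge\alpha_t$, where the $\alpha_t$ are connection forms. Let $J'$
be the lift of $J_R$ on $\ker dt\cap\ker\alpha_t$, and the standard structure on the
fibres of $\pi$, which are discs with radial coordinate $\sqrt\tau$. It is adapted
and $\om$-compatible off $R$, and $\pi$ is holomorphic. Along $R$ it agrees with
$J_\V$: both equal $J_R$ on $TR$ and the rotation on the normal weight space of
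the circle action.

Choose a smooth function $h$ with $0\le h'\le1$, equal to $t$ for $t\le\frac18$ and
constant for $t\geq\frac18+\delta$. The form
\[\beta_0=\pi^*\omega_{h(t)}+h'(t)\,dt\wedge\alpha_{h(t)}\]
is the pull-back of $\om$ under $t\mapsto h(t)$. It extends to a closed form on
$\Nc$, equal to $\om$ for $t\le\frac18$. For $\frac18\le t\le\frac18+\delta$ and a
vector $v$ with horizontal and vertical parts $v_1,v_2$, we have
\[\beta_0(v,J'v)\geq C^{-1}|v_1|^2+h'(t)\big(C^{-1}|v_2|^2-C\delta|v_1||v_2|\big),\]
with $C$ independent of $\delta$. So for small $\delta$, $\beta_0(v,J'v)\geq0$ on
$\{t\geq\frac18\}$, with strict inequality when $d\pi(v)\neq0$. Consequently
$\beta=(1-\epsilon)\beta_0+\epsilon\om$ tames $J'$ on $\{t\geq\frac18\}$, including along
$R$.

Using Lemma \ref{adapted}, change $J'$ into $J_\V$ in a very small neighbourhood of
$R$. The change is $C^0$-small, so $\beta$ still tames the result. Extend it over
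$\{t<\frac18\}$ by an $\om$-compatible structure, generic near the Lagrangians. This
is our $J$.

The closed form $\om-\beta$ is supported in the disc bundle $\{t\geq\frac18\}$. Its
integral over a fibre is $\lambda=(1-\epsilon)(\frac12-h(\frac12))$, which exceeds
$\frac13$ for small $\delta$ and $\epsilon$. It is thus $\lambda$ times a Thom form, and
$A(u)=\int u^*\beta+\lambda\,u\cdot R\geq\frac13\,u\cdot R$.
\end{proof}

\subsection{Computation}

\begin{prop}\label{torus}
If $c\neq0$, then $HSI'(T^3,c)=0$.
\end{prop}

\begin{proof}
It is enough to prove vanishing with coefficients in each field $\Bbbk$ of
characteristic different from $2$. For an admissible class, Scaduto
\cite[Theorem 1.3]{Sc} shows that $I^\#\simeq\ker(u^2-64)\otimes H_*(S^3)$ over
$\Bbbk$, where the operator $u^2-64$ acts on four consecutive degrees of Floer's
instanton homology. For $T^3$ these four degrees have total dimension one, and
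$u^2=64$ \cite[\S6]{F}. Hence
\begin{equation}\label{dimtwo}
\dim I^\#(T^3,c;\Bbbk)=2 .
\end{equation}

We may assume that $c$ is the third circle factor. Before perturbation,
\[L_0\cap L_1=\{(A,B,C)\in SU(2)^3\mid[A,B]=-1,\ C=\pm1\}\]
consists of two copies of $SO(3)$. They are exchanged by $\varepsilon$, for $\xi$ the
third coordinate. The adjoint representation is a sum of three non-trivial
characters of $\zz^3$, so its first cohomology vanishes and the intersection is
clean. Perturb, $\varepsilon$-invariantly, by a small Morse function with four
critical points on each copy. We get generators $x_i$ and $y_i=\varepsilon x_i$,
$0\le i\le3$, such that $x_i$ is joined to $x_j$ by a continuous strip in $\N$ of
index $i-j$ and arbitrarily small area.

Take $J$ as in Proposition \ref{area}, and let $u$ be a $J$-strip of index one from
$x_i$ or $y_i$ to $x_j$ or $y_j$. By Lemmas \ref{index} and \ref{invol}, $A(u)$ is
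close to $(1-i+j)/8$ and close to $\frac12\zz$. Moreover $A(u)-\frac12u\cdot R$ is
close to an integer exactly when both ends are in the same copy of $SO(3)$. There
are two cases.
\begin{itemize}
\item $j=i-1$ and $A(u)$ is close to $0$. Then $u\cdot R=0$, and both ends are in the
same copy.
\item $(i,j)=(0,3)$ and $A(u)$ is close to $\frac12$. Then $u\cdot R\le1$. So
$u\cdot R=1$ if the ends are in the same copy, and $u\cdot R=0$ otherwise.
\end{itemize}
The Floer differential in $\M$ is therefore $D=\partial_0+2\partial_1$.

This differential is independent of the regular almost complex structure on $\M$.
Indeed a continuation strip of index zero joins $x_i$ or $y_i$ to $x_i$ or $y_i$. By
Lemma \ref{invol} it has area zero, so it is constant. It follows that
$\varepsilon$ preserves the entries of $D$ up to sign. In the bases $(x_i,y_i)$, the
blocks of $D$ from $i$ to $i-1$ and from $0$ to $3$ are
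\[\begin{pmatrix}d_i&0\\0&\pm d_i\end{pmatrix}\quad(i=1,2,3),\qquad
\begin{pmatrix}a&\pm n\\ n&\pm a\end{pmatrix},\]
and $\partial_0$ is obtained by replacing $a$ with $0$.

By Theorem \ref{thB} and \eqref{dimtwo}, $D$ has rank $3$ over $\Bbbk$. The first
three blocks have even rank. So their ranks add up to $2$ and the last block has
rank one, which forces $n\neq0$ in $\Bbbk$. Then $\partial_0$ has rank $4$ on a space
of dimension $8$, and is acyclic.
\end{proof}

\section{Surgery}

In this section we deduce Theorem \ref{thA} from Proposition \ref{torus}. Any three
slopes at pairwise distance one can be ordered and oriented as in
\eqref{triangle}, starting from any one of them. We also use three facts from
\cite[Chapter 4]{C}:
\begin{itemize}
\item $HSI$ of a connected sum is the direct sum of the tensor product and the
torsion product of the groups of the summands;
\item the Euler characteristic of $HSI(Y,c)$ is $\pm|H_1(Y;\zz)|$ if $b_1(Y)=0$, and
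is zero otherwise;
\item $HSI(L(p,q),c)$ is free of rank $|p|$ for every $c$.
\end{itemize}

\subsection{Reduction to products}

\begin{lemma}\label{unit}
Let $S\subset Y$ be a closed connected oriented surface with $c\cdot S$ odd. If
$HSI'(S\times S^1,c')=0$ whenever $c'\cdot S$ is odd, then $HSI'(Y,c)=0$.
\end{lemma}

\begin{proof}
The surface $S$ does not separate $Y$. Let $W$ be a regular neighbourhood of the
union of $S$ and a loop meeting it once. The boundary of $W$ is connected, so $c$
is the sum of a class in $W$ and a class in its complement. Put the base point on
$\partial W$. The two pieces define generalized Lagrangian correspondences
\[\underline L\colon pt\to\Nc(\partial W),\qquad
\underline L'\colon\Nc(\partial W)\to pt,\]
with $HSI(Y,c)=HF(\underline L,\underline L')$. By \cite[\S4.2]{C},
$HF(\underline L,\underline L^T)$ is the group $HSI$ of the double of $W$. This
double is $(S\times S^1)\#(S^2\times S^1)$, with a class that is odd on $S$. By the
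K\"unneth formula, $HF(\underline L,\underline L^T)\otimes\zh=0$.

As in the extended Donaldson category \cite{WW}, a quilted pair of pants defines a
product
\[HF(\underline L,\underline L^T)\otimes HF(\underline L,\underline L')\to
HF(\underline L,\underline L'),\]
and a quilted cap defines a class $1\in HF(\underline L,\underline L^T)$. These are
relative invariants of trivial fibrations. In the present setting such invariants
are constructed, with their gluing law and deformation invariance, in
\cite[\S\S5.1.4, 5.1.6]{C}. Gluing the cap to the pants gives a quilted strip, so
multiplication by $1$ is an isomorphism. Since $1$ vanishes over $\zh$, so does
$HF(\underline L,\underline L')$.
\end{proof}

\begin{lemma}\label{knot}
Let $K\subset Y$ bound a Seifert surface of genus $h$. If the hypothesis of Lemma
\ref{unit} holds in genus $h$, then $HSI'(Y_{1/n}(K),c)\simeq HSI'(Y,c)$ for all $n$
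and $c$. In particular this holds for $h=1$.
\end{lemma}

\begin{proof}
Represent $c$ by a curve in the knot complement having even intersection with the
Seifert surface. Apply \eqref{triangle} to the slopes $0$, $1/n$ and $1/(n+1)$, with
$\alpha$ the slope $0$. The class $c_\alpha+k_\alpha$ is odd on the capped Seifert
surface, so by Lemma \ref{unit} its term vanishes over $\zh$. The hypothesis for
$h=1$ is Proposition \ref{torus}.
\end{proof}

\subsection{Proof of Theorem \ref{thA}}

\paragraph{Integral homology spheres}
Every integral homology sphere $Y$ is obtained by surgery, with coefficients
$\pm1$, on a boundary link in $S^3$ \cite{Ma}. A boundary link can be turned into the
unlink by crossing changes between strands of the same component \cite{CF}.

Such a crossing change is a $\pm1$ surgery on a circle bounding a disc which meets
that component twice, with opposite signs. It leaves the framings unchanged. Tubing
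the disc along the component shows that the circle bounds a surface of genus one
in the link complement, hence in the surgered manifold. By Lemma \ref{knot},
\[HSI'(Y)\simeq HSI'(S^3)=\zh .\]

\paragraph{Rational homology spheres}
Suppose first that $Y$ is a surgery on a link with pairwise linking numbers zero,
with non-zero integer coefficients $p_i$. We show by induction on $\sum|p_i|$ that
$HSI'(Y,c)$ is free of rank $\prod|p_i|$ for all $c$, using the observation of
Ozsv\'ath and Szab\'o recalled in \cite[\S5.3]{C}.

The case where all $|p_i|=1$ has just been treated. Otherwise choose $i$ with
$|p_i|\geq2$, and apply \eqref{triangle} to the slopes $p_i$, $p_i-\mathrm{sign}(p_i)$
and $\infty$. The last two terms are free, and their ranks add up to $\prod|p_i|$.
The first has at least this rank, by its Euler characteristic. So the map between
the two free terms has rank zero and vanishes, and the first term is free of the
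stated rank.

By Ohtsuki's lemma \cite[Corollary 2.5]{O}, any rational homology sphere has such a
surgery description after connected sum with suitable lens spaces. The K\"unneth
formula then shows that $HSI'(Y,c)$ is free of rank $|H_1(Y;\zz)|$. As $HSI(Y,c)$ is
finitely generated, this proves (ii).

\paragraph{Admissible classes}
Let $Y$ be a surgery on a link with pairwise linking numbers zero and coefficients
in $\{0,\pm1\}$. The meridians of the $0$-framed components form a basis of
$H_1(Y;\zz/2)$. Let $c$ have non-zero coefficient on the meridian of one such
component $K$. We show by induction on $b_1(Y)$ that $HSI'(Y,c)=0$.

If $b_1(Y)=1$, apply \eqref{triangle} to the slopes $0,1,\infty$ on $K$. It presents
$HSI'(Y,c)$ as an extension of the kernel by the cokernel of a map $\zh\to\zh$. So
this group either has rank $2$ or is finite cyclic. By Lemma \ref{invol} it is of
the form $B\oplus B$, where $B$ is the sum of four consecutive degrees. The Euler
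characteristic vanishes, so $B$ has even rank. This rules out rank $2$, and a
finite cyclic group of the form $B\oplus B$ is trivial.

If $b_1(Y)>1$, apply \eqref{triangle} to the slopes $0,1,\infty$ on another $0$-framed
component. The classes on the other two manifolds still have non-zero coefficient
on the meridian of $K$, so both of their terms vanish by induction.

For $S$ of genus $h$, the manifold $S\times S^1$ is the $0$-surgery on a link of
$2h+1$ components with pairwise linking numbers zero. The hypothesis of Lemma
\ref{unit} thus holds in every genus. Now (i) follows from Lemma \ref{unit}, and
(iii) from Lemma \ref{knot}. \qed

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{corMW}]
Let $Y$ be an integral homology sphere. By Theorem \ref{thA}, $HSI(Y)\otimes\qq$ has
dimension one. It suffices to check that $\widetilde{HF}(Y)$ does too, since the
relative gradings then agree automatically. This is a consequence of Fr{\o}yshov's
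work, as follows.

Donaldson's complex consists of two copies of the rational instanton complex and
one copy of $\qq$. Let $I_*$ be the rational instanton homology. The spectral
sequence of the three-step filtration starts from $I_*\oplus\qq\oplus I_*$. Its
differentials are $\delta\colon I_*\to\qq$ and $\delta'\colon\qq\to I_*$, followed by a
non-zero multiple of $u\colon\ker\delta\to\operatorname{coker}\delta'$. Since
$\delta'\delta=0$, one of these two maps vanishes. Reversing the orientation dualizes
the complex, so we may assume $\delta'=0$. Then
\[\dim\widetilde{HF}(Y)=1+2\dim\ker(u|_{\ker\delta}).\]
This kernel lies in Fr{\o}yshov's reduced group, which in this case is
$\bigcap_n\ker(\delta u^n)$. On that group $u^2-64$ is nilpotent
\cite[Theorem 10]{F}, so $u$ is invertible and the kernel is zero.

For the second claim, $\widehat{HF}$ has dimension $3$ for the Brieskorn sphere
$\Sigma(2,3,7)$ and dimension $1$ for $\Sigma(2,3,5)$, over every field \cite{OS}. In
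characteristic different from $2$, $HSI(\Sigma(2,3,7))$ has dimension $1$ by Theorem
\ref{thA}. In characteristic $2$, $HSI(\Sigma(2,3,5))$ has dimension greater than $1$
by Theorem \ref{thB}, because $I^\#(\Sigma(2,3,5))$ has $2$-torsion
\cite[Theorem 1.5]{Bh}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corsurg}]
Theorem \ref{thA} gives the rank and shows that the torsion is a $2$-group. Each
non-trivial cyclic summand of the torsion contributes $2$ to the dimension with
coefficients in $\zz/2$. That dimension is $q\,r(K)+|p-q\,m(K)|$ by Theorem
\ref{thB}.
\end{proof}

\section{Perspectives}\label{persp}

For rational homology spheres and for admissible classes, Theorems \ref{thA} and
\ref{thB} give the dimension of $HSI$ over every field. They give the number of
cyclic summands of its torsion, but not their orders. We have not been able to
settle the integral statement.

\begin{question}
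In these two cases, is $HSI(Y,c)$ isomorphic, over $\zz$ and with its
$\zz/8$-grading, to the instanton group $\widetilde I(Y,c)$ described in
\cite[\S2]{GM}?
\end{question}

When $b_1(Y)>0$ and $c$ is not admissible, Theorem \ref{thB} and Theorem
\ref{thA}(iii) still apply, but we have no closed formula for $HSI'(Y,c)$. We expect
one in terms of the torsion of $H_1(Y;\zz)$ and the triple cup product. Finally, we
have not shown that the isomorphism of Theorem \ref{thB} commutes with the
cobordism maps of \cite{C,C2}.

\end{document}
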